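\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\osc}{\operatorname{osc}}

\title{Generic Turbulence in Ward's Integrable Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ward's chiral model is an integrable wave equation in $2+1$ dimensions with a
positive conserved energy. We show that on every flat torus its generic smooth
solution is unbounded in $H^s$ for all $s>3/2$, and outgrows every power
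$|t|^\gamma$ with $\gamma<s-3/2$ along a sequence of times. The proof rests on
the null monodromy condition, which Anand used on the plane to single out
solitons.
\end{abstract}

\section{Introduction}

The classical integrable equations behave very regularly on a circle. Smooth
solutions of the Korteweg--de Vries equation \cite{MT} and of the defocusing
cubic Schr\"odinger equation \cite{GK} move on compact invariant tori, and
their conservation laws bound every Sobolev norm for all time. One would like to
know whether this remains true for integrable models in two space dimensions.

We show that for Ward's chiral model \cite{Wa} it fails near every solution. Let
$\T=\R^2/\Lambda$ be a flat torus, let $G=\mathrm{SU}(N)$ with $N\ge2$, and let
$\g$ be its Lie algebra, with the inner product $-\operatorname{tr}\xi\eta$. For
$J\colon\T\times\R\to G$ write $j=J^{-1}dJ=j_t\,dt+j_x\,dx+j_y\,dy$. Ward's
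equation is
\begin{equation}\label{ward}
 \partial_tj_t-\partial_xj_x-\partial_yj_y+[j_y,j_t]=0 .
\end{equation}
A \emph{datum} is a point $(J,j_t)|_{t=0}$ of the completely metrisable space
$\mathcal P=C^\infty(\T,G\times\g)$. We measure solutions by
\[
 \|J(t)\|_s=\|j(t)\|_{H^{s-1}(\T)} ,
\]
where all three components of $j$ are included. The energy $\frac12\|J(t)\|_1^2$
is conserved. At bounded energy, the fractional Leibniz rule and interpolation
give $\|J\|_s\le C(1+\|J\|_{H^s}+\|\partial_tJ\|_{H^{s-1}})$, so our lower
bounds also hold for the usual Sobolev norms.

The integrability of \eqref{ward} is carried by the operators
\begin{equation}\label{X}
 X_\theta=\cos\theta\,\partial_x+\sin\theta\,\partial_y
 +\tfrac12(1+\cos\theta)\,j_x+\tfrac12\sin\theta\,(j_t+j_y).
\end{equation}
On the plane, Anand \cite{An} identified the analytic solutions for which
$X_\theta$ has null monodromy along every line with holomorphic bundles on a
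compact surface, and conjectured that these are all the pure solitons. On a
torus we impose null monodromy in just one closed direction. Such data turn out
to be dense, and to be limits of turbulent ones.

The $\mathrm U(1)$ model gives no hint of this. There \eqref{ward} is the linear
wave equation for $\log J$, each Fourier mode keeps its energy, and
$\|J(t)\|_s$ is constant for every $s$.

\begin{main}
Let $\T$ be any flat torus and $N\ge2$. Every datum in $\mathcal P$ has a unique
smooth solution for all time, and the following hold.
\begin{enumerate}
\item[\bf1)] The data for which
\begin{equation}\label{grow}
 \limsup_{t\to+\infty}\frac{\|J(t)\|_s}{t^{s-3/2}}>0
 \quad\text{and}\quad
 \limsup_{t\to+\infty}\frac{\|j(t)\|_{C^\alpha}}{t^{\alpha}}>0 ,
\end{equation}
for all $s>3/2$ and $0<\alpha<1$, are dense in $\mathcal P$.
\item[\bf2)] The data for which, in both directions of time,
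\[
 \limsup_{t\to\pm\infty}\frac{\|J(t)\|_s}{|t|^{\gamma}}=\infty
 \qquad\text{for all $s>3/2$ and $\gamma<s-3/2$}
\]
form a dense $G_\delta$ subset of $\mathcal P$. The same is true for
$\|j(t)\|_{C^\alpha}$, with $0<\alpha<1$ and $\gamma<\alpha$.
\end{enumerate}
\end{main}

There is no condition on the size of the data, on their spectrum or on the
lattice. The next statement follows at once.

\begin{corollary}
Let $s>3/2$. The data whose orbits are bounded in $H^s$ form a meagre set. A
conserved quantity which controls $\|J\|_s$ is unbounded on every nonempty open
subset of $\mathcal P$. No such subset is filled by compact invariant tori, so
none has Birkhoff coordinates like those of the Korteweg--de Vries equation.
\end{corollary}

\subsection*{Earlier work}
The Cauchy problem on the plane has been treated by inverse scattering
\cite{DTU,Wu} and by bilinear estimates \cite{Cz,BC}. On the torus, Dai and
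Terng \cite{DT} used B\"acklund transformations to construct time-periodic and
homoclinic solutions; see \cite{TU} for one space dimension. These are special
families, and leave the behaviour of a typical solution open.

Bourgain \cite{Bo} asked whether Hamiltonian equations on tori have unbounded
Sobolev orbits. For the cubic Schr\"odinger equation, arbitrarily large finite
growth was found in \cite{CKSTT}, and Chen has recently constructed or announced
unbounded orbits \cite{Ch1,Ch2}. The use of Baire's theorem in this setting is
due to Hani \cite{Ha}. The closest result to ours is that of G\'erard and
Grellier \cite{GG}, who proved generic superpolynomial growth for the cubic
Szeg\H o equation, which is integrable, nonlocal and one-dimensional. Generic
unboundedness is also known for the two-dimensional Euler equation \cite{AS}. We
know of no published theorem giving generic growth among all smooth data for a
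semilinear wave equation on a compact manifold.

\subsection*{Construction of solutions}
Global existence is a short deduction from known results (\S\ref{sglobal}), and
we claim no novelty for it. The rest of the proof has three steps.

In \S\ref{sdrift} we attach to each null plane in a closed direction a time
integral of the Higgs field, called the drift. If the drift grows linearly and
fails to commute with the monodromy, then a shock forms on that plane in
infinite time. The effect is related to pulse compression in a long laser
amplifier \cite{MN}.

In \S\ref{swave} we add a plane wave to a given solution, exactly and for all
time. This changes the monodromy on a chosen plane and leaves the drift there
untouched.

It remains to find solutions with nonzero drift, although we cannot compute it.
In \S\ref{sdense} we show that, for suitable data, the drifts in two nearby
directions cannot both vanish.

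\section{Null planes and the Bogomolny equations}

Given $J$, define a connection $\nabla=d+A$ and a Higgs field $\Phi$ by
\begin{equation}\label{gauge}
 A_x=-\Phi=\tfrac12j_x,\qquad A_t=A_y=\tfrac12(j_t+j_y).
\end{equation}
For a direction $\theta$ put $\e=(\cos\theta,\sin\theta)$ and
$\e^\perp=(-\sin\theta,\cos\theta)$, and use the coordinates
\[
 u=\e\cdot(x,y),\qquad p=\e^\perp\cdot(x,y)-t,\qquad v=t .
\]
Thus $\partial_u=\partial_\e$, $\partial_p=\partial_{\e^\perp}$ and
$\partial_v=\partial_t+\partial_{\e^\perp}$. The level sets of $p$ are null
planes, and the operators
\[
 X=X_\theta=\nabla_u-\Phi=\partial_u+a,\qquad V=V_\theta=\nabla_v
\]
act along them. The first is \eqref{X}. On $\g$-valued functions they act in the
adjoint representation. They commute for all $\theta$ exactly when the Bogomolny
equations
\[
 [\nabla_x,\nabla_y]=-\nabla_t\Phi,\qquad
 [\nabla_t,\nabla_x]=\nabla_y\Phi,\qquad
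 [\nabla_y,\nabla_t]=\nabla_x\Phi
\]
hold. In the gauge \eqref{gauge} the first two are identities, and the third is
\eqref{ward} in the form $(\partial_t-\partial_y)(j_t+j_y)=\partial_xj_x$. They
also give
\begin{equation}\label{comm}
 [V,\nabla_p]=-X\Phi,\qquad [X,\nabla_p]=-(V-2\nabla_p)\Phi .
\end{equation}

Call $\theta$ \emph{closed} if $\e$ is parallel to a nonzero vector of $\Lambda$
and $\sin\theta\ne0$. The lines in this direction then close up after a length
$\ell$, and $p$ ranges over a circle. Closed directions are dense, and only
finitely many have $\ell$ below a given bound. A bar will denote the mean over
$u$.

Since $\sin\theta\neq0$, we can solve \eqref{X} for $j_t$. \emph{A datum is
therefore the same as a pair $(J,X_\theta)$, with $a$ an arbitrary smooth
$\g$-valued function, and it depends continuously on $(J,a,\theta)$.}

A \emph{frame} in the closed direction $\theta$ is a smooth $g\colon\T\to G$
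such that
\[
 X=g^{-1}\circ(\partial_u+\rho)\circ g
\]
at $t=0$, where the \emph{amplitude} $\rho\in\g$ depends on $p$ alone. We then
write the datum as $(J,g,\rho)$. The monodromy of $X$ around the closed lines is
$g^{-1}\exp(-\ell\rho)g$. Conversely, suppose that the monodromy has this form,
with $g$ and $\rho$ smooth, on a circle crossing each line once. Then $g$
extends along the lines to a frame. In particular, null monodromy means that
there is a frame with $\rho=0$. A frame is \emph{small} if $\ell|\rho|<1$
everywhere.

We always extend a frame in time by requiring $V=g^{-1}\circ\partial_v\circ g$.
Since $[X,V]=0$, the formula for $X$ then holds at all times, with the same
function $\rho(p)$.

\section{Global solutions from the twistor construction}\label{sglobal}

We use two known facts. Put $\lambda=e^{i\theta}$, and call a smooth loop in
$\mathrm{GL}(N,\mathbb C)$ \emph{holomorphic} if neither it nor its inverse has
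negative Fourier modes.
\begin{itemize}
\item On a closed Euclidean disc, for any smooth connection and Higgs field,
$X_\theta\psi_0=0$ has a smooth solution $\psi_0(x,y,\lambda)$ which is a
holomorphic loop at each point. This is due to Eskin and Ralston \cite{ER}; we
use the form in \cite[Theorem 1.3]{BP}.
\item A smooth family of positive definite Hermitian loops factorises smoothly
as $\psi^*\psi$ with $\psi$ holomorphic. The factor $\psi$ is unique up to a
unitary left factor independent of $\lambda$ \cite[Theorem 8.1.1]{PS},
\cite[\S2.1]{BP}.
\end{itemize}
The second is the usual way of producing solutions from twistor data
\cite{Ma,DTU}.

\begin{lemma}\label{global}
Every datum has a unique smooth solution on $\T\times\R$. On compact time
intervals it depends continuously on the datum, and smoothly on parameters.
\end{lemma}

\begin{proof}
Lift the datum to the disc $|z|\le R$, where $z=x+iy$, and take $\psi_0$ as
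above. As $a$ is skew-Hermitian, $\psi_0^*\psi_0$ is a function $P(p,\lambda)$.
On the double cone $|z|+|t|<R$ we have $|p|<R$, so we can factorise
$P(p,\lambda)=\psi^*\psi$ there. The vector fields
\[
 \partial_u=\lambda\partial_z+\lambda^{-1}\partial_{\bar z},\qquad
 \partial_v=\partial_t+i\lambda\partial_z-i\lambda^{-1}\partial_{\bar z}
\]
annihilate $p$. Hence $-(\partial_u\psi)\psi^{-1}$ and
$-(\partial_v\psi)\psi^{-1}$ are skew-Hermitian. They have no modes below $-1$,
and the coefficient of $\lambda^{-1}$ in the second is $-i$ times that in the
first. So they equal $A_u-\Phi$ and $A_v$ for some pair $(A,\Phi)$ independent
of $\lambda$. This pair solves the Bogomolny equations, because $X\psi=V\psi=0$.

By \eqref{X}, $\psi_0=c_-(y)$ at $\lambda=-1$ and $\psi_0=J^{-1}c_+(y)$ at
$\lambda=1$, for some functions $c_\pm$. Fix the unitary factor by
$\psi|_{\lambda=-1}=c_-(y+t)$, so that $\psi=\psi_0$ at $t=0$. Define the
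unitary map $J=c_+(y-t)\,\psi|_{\lambda=1}^{-1}$. The equations $X\psi=V\psi=0$
at $\lambda=\pm1$ are now \eqref{gauge}. Thus $J$ solves \eqref{ward} with the
given datum. Also $\det J=1$, since $\log\det J$ solves the linear wave equation
with zero data.

Smooth solutions of a semilinear wave equation are unique in cones. We may
therefore let $R\to\infty$, and the resulting solution is periodic. Dependence
on the data follows from the standard energy estimates along a smooth solution.
\end{proof}

\section{Drift and growth}\label{sdrift}

Fix a solution, a closed direction and a frame $g$ with amplitude $\rho$. Put
\[
 w=gA_pg^{-1}-(\partial_pg)g^{-1},\qquad \Psi=g\Phi g^{-1}+\tfrac12\rho ,
 \qquad D(p,T)=\int_0^T\overline{\Psi}(p,v)\,dv .
\]
We call $D$ the \emph{drift}, and say that the solution \emph{drifts at $p$} if
$D(p,T)$ is not $o(T)$ as $T\to+\infty$.

\subsection*{Conservation laws}
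Conjugated by $g$, the operators $X$, $V$, $\nabla_p$ become $\partial_u+\rho$,
$\partial_v$, $\partial_p+w$. We work in this gauge until the end of the next
proof. Let $c\in\g$ be a constant commuting with every $\rho(p)$, and put
$\Psi_c=\Psi-\frac12c$ and $X_c=\partial_u+\ad c$. We have
\[
 [X,\nabla_p]=Xw-\rho',\qquad
 (\partial_v-2\nabla_p)\tfrac12(\rho-c)=-\rho'+[\rho-c,w],
\]
so \eqref{comm} becomes
\begin{equation}\label{system}
 \partial_vw=-X\Psi_c,\qquad (\partial_v-2\nabla_p)\Psi_c=-X_cw .
\end{equation}

\begin{lemma}\label{cons}
Suppose that $X_c=\mathcal MX$, where $\mathcal M(p)$ is a symmetric Fourier
multiplier in $u$, independent of $v$. Then
\[
 \partial_v\,\overline{\langle\mathcal Mw,w\rangle+|\Psi_c|^2}
 =2\,\partial_p\,\overline{|\Psi_c|^2}.
\]
\end{lemma}

\begin{proof}
By \eqref{system} and the skew-symmetry of $X_c$,
\[
 \tfrac12\partial_v\overline{\langle\mathcal Mw,w\rangle}
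 =-\overline{\langle w,X_c\Psi_c\rangle}
 =\overline{\langle X_cw,\Psi_c\rangle}
 =-\tfrac12(\partial_v-2\partial_p)\overline{|\Psi_c|^2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{bounds}
If the frame is small, then for all $t$, all $p$ and all $T\ge1$,
\[
 \|w-\bar w\|_{L^2(\T)}\le C,\qquad
 \int_0^T\overline{|j|^2}(p,v)\,dv\le CT,\qquad |D(p,T)|\le CT .
\]
Moreover $\bar w(p,v)=\bar w(p,0)-[\rho(p),D(p,v)]$.
\end{lemma}

\begin{proof}
Suppose that $\partial_vE=\partial_pf$ and $0\le f\le2E$. Then $\int E\,dp$ is
constant. The function $p\mapsto\int_0^Tf\,dv$ has oscillation at most
$\int E\,dp$ and mean $O(T)$, so it is $O(T)$ everywhere.

Apply this to Lemma \ref{cons} with $c=0$. Take $\mathcal M=0$ on constants and
$\mathcal M=\partial_uX^{-1}$ on functions of mean zero. On the latter,
$\frac12\le\mathcal M\le2$ because $\|\ad\rho\|<2/\ell$. We obtain the first
bound, and $\int_0^T\overline{|\Psi|^2}\,dv\le CT$. This bounds $D$, and the
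contribution of $j_x=-2\Phi$ to the second estimate.

Apply it again to the energy identity, which reads
\[
 \partial_v\,\overline{|j_t|^2+|j_x|^2+|j_y|^2}
 =\partial_p\,\overline{|j_u|^2+|j_v|^2}.
\]
This controls $j_u$ and $j_v$. Since $\sin\theta\ne0$, the vectors
$\partial_u,\partial_v,\partial_x$ form a basis, and the second estimate
follows. The last formula is the mean of the first equation in \eqref{system}.
\end{proof}

\subsection*{Formation of a shock}
Call a datum \emph{turbulent} if it satisfies \eqref{grow} for all $s>3/2$ and
$0<\alpha<1$.

\begin{proposition}\label{shock}
Suppose that the frame is small, and that $[\rho(p_0),D(p_0,T)]$ is not $o(T)$
for some $p_0$. Then the datum is turbulent.
\end{proposition}

\begin{proof}
Let $\|\cdot\|_T$ be the $L^2$ norm in $(u,v)\in[0,\ell]\times[0,T]$, with the
measure normalised to have mass one. By Lemma \ref{bounds}, $\|j(p)\|_T\le C$
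for all $p$. Put
\[
 \osc(T)=\sup_{0\le p-p_0\le1/T}\|j(p)-j(p_0)\|_T .
\]

We first show that $\osc(T)\to0$ if \eqref{grow} fails. For the H\"older norm
this is clear. Suppose that $\|J(t)\|_s=o(t^{s-3/2})$. Cut off $j$ near $p_0$,
and regard it as a function of $p$ with values in the Hilbert space normed by
$\|\cdot\|_T$. It is bounded, and its $H^{s-1}$ norm is $o(T^{s-3/2})$. Split it
smoothly at frequency $\delta T$. The low part has Lipschitz constant
$O(\delta T)$. The high part has supremum at most
$C(\delta T)^{3/2-s}\,o(T^{s-3/2})=o(1)$. Hence $\limsup\osc(T)\le C\delta$ for
every $\delta>0$.

Now assume that $\osc(T)\to0$, and put
\[
 \rho_0=\rho(p_0),\qquad K(v)=T^{-1}[\rho_0,D(p_0,v)]\quad(0\le v\le T).
\]
We will prove that $K(T)\to0$, contrary to the hypothesis. Fix $0<\eta<1$, put
$p_1=p_0+\eta/T$, and let $p\in[p_0,p_1]$. The constants below do not depend on
$\eta$ or $T$, and $o(1)$ refers to $T\to\infty$.

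The field $Y=g^{-1}\rho g$ is $-1/\ell$ times the logarithm of the monodromy.
The monodromy is a Lipschitz function of $a\in L^1(du)$, and the logarithm is
Lipschitz on $\{\exp\xi:|\xi|\le1\}$. Therefore
\begin{equation}\label{Ysmall}
 \|Y(p_1)-Y(p_0)\|_T\le C\osc(T)=o(1).
\end{equation}

We now compute this difference from the drift. By Lemma \ref{bounds} and the
conservation of energy,
\[
 (\partial_pg)g^{-1}=gA_pg^{-1}-w=[\rho,D]+f ,
\]
with $f$ bounded in $L^2(\T)$ uniformly in time. Define $R(p,v)\in G$ by
$\partial_pR=[\rho,D]R$ and $R(p_0,v)=1$. Then $\partial_p(R^{-1}g)=R^{-1}fg$,
so the Cauchy--Schwarz inequality gives
\begin{equation}\label{gR}
 \|g(p)-R(p)g(p_0)\|_T\le CT^{-1/2}.
\end{equation}
Since $|D|\le CT$, we have $|R-1|\le C\eta$, and thus
$\|g(p)-g(p_0)\|_T\le C\eta+o(1)$. It follows that, for $0\le v\le T$,
\begin{align*}
 T^{-1}|D(p,v)-D(p_0,v)|
 &\le\|\Phi(p)-\Phi(p_0)\|_T+2\|g(p)-g(p_0)\|_T\|\Phi(p_0)\|_T+o(1)\\
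 &\le C\eta+o(1).
\end{align*}
Inserting this in the equation for $R$ gives, uniformly in $v$,
\[
 R(p_1,v)=1+\eta K(v)+O(\eta^2)+o(1).
\]
Together with \eqref{gR}, this yields in the norm $\|\cdot\|_T$
\[
 g(p_0)\bigl(Y(p_1)-Y(p_0)\bigr)g(p_0)^{-1}
 =R^{-1}\rho_0R-\rho_0+o(1)=\eta[\rho_0,K]+O(\eta^2)+o(1).
\]

Comparing with \eqref{Ysmall}, we find $\limsup\|[\rho_0,K]\|_T\le C\eta$ for
every $\eta$. The skew operator $\ad\rho_0$ is injective on its own range, so
$\|K\|_T\to0$. Finally, Lemma \ref{bounds} gives
$|K(T)-K(v)|\le C(1-v/T)^{1/2}$. Averaging over $(1-\delta)T\le v\le T$ shows
that $|K(T)|\le C\delta^{1/2}+\delta^{-1/2}\|K\|_T$. Hence $K(T)\to0$.
\end{proof}

\section{Plane-wave deformations}\label{swave}

Put $\mu=\cos^2(\theta/2)$ and $\kappa=\tan(\theta/2)$. Write
$\partial_\pm=\partial_t\pm\partial_y$ and $j_+=j_t+j_y$, so that
$a=\mu(j_x+\kappa j_+)$. Let $\tilde\partial_x=\partial_x+\ad j_x$ and
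$\tilde\partial_+=\partial_++\ad j_+$. The linearisation of \eqref{ward}, for
$Z=J^{-1}\delta J$, is
\begin{equation}\label{lin}
 \partial_-\tilde\partial_+Z=\partial_x\tilde\partial_xZ .
\end{equation}
By taking linear combinations, the conditions $XZ=VZ=0$ are equivalent to
\[
 \tilde\partial_+Z=\kappa\,\partial_xZ,\qquad
 \tilde\partial_xZ=\kappa\,\partial_-Z ,
\]
and these imply \eqref{lin}. This is the familiar source of the hidden
symmetries of the self-duality equations \cite{MW}. For such a $Z$, the
variation of $a$ is
\begin{equation}\label{da}
 \mu(\tilde\partial_xZ+\kappa\,\tilde\partial_+Z)=\partial_xZ+\mu[j_x,Z].
\end{equation}
We will integrate these infinitesimal symmetries.

Let $\dd=(J,g,\rho)$ be a datum, and let $h(p)\in\g$ be such that $\rho$, $h$
and $h'$ commute at each point. A \emph{deformation with profile $h$} is a
smooth family $(J,g)(\tau)$, $|\tau|\le\tau_0$, starting from the given one,
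such that the data with amplitude $\rho_\tau=\rho-\tau\sin\theta\,h'$ satisfy
\begin{equation}\label{def}
 \partial_\tau J=JZ,\qquad \partial_\tau a=\partial_xZ+\mu[j_x,Z],
 \qquad\text{where } Z=g^{-1}hg .
\end{equation}
We allow $h$ and the deformation to be defined only on a band $\{p\in I\}$,
where $I$ is an interval or the whole circle.

\subsection*{Cutting off a deformation}
Let $F(p)$ be a real function supported in $I$, with $|F|\le\tau_0$. Define a
datum on the whole torus by
\[
 \dd^F=\bigl(J|_{\tau=F(p)},\ g|_{\tau=F(p)},\ \rho-\sin\theta\,(Fh)'\bigr).
\]

\begin{lemma}\label{cut}
If $F(p_0)=0$, then $\dd^F$ and $\dd$ have the same drift $D(p_0,T)$ for all
$T$.
\end{lemma}

\begin{proof}
We first check that $\dd^{rF}$, $0\le r\le1$, satisfies \eqref{def} with
parameter $r$ and profile $Fh$. Mark its fields with the index $r$, and evaluate
the unmarked fields at $\tau=rF(p)$. Since $\partial_xp=-\sin\theta$,
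\[
 Z_r=FZ,\qquad a_r=a-r\sin\theta\,F'Z,\qquad (j_r)_x=j_x-r\sin\theta\,F'Z .
\]
Clearly $\partial_rJ_r=J_rZ_r$. Both $\partial_ra_r$ and
$\partial_xZ_r+\mu[(j_r)_x,Z_r]$ are equal to
\[
 F\bigl(\partial_xZ+\mu[j_x,Z]\bigr)-\sin\theta\,F'\,(Z+rF\partial_\tau Z).
\]

Now solve \eqref{ward} for each $r$, extend the frames $g_r$ in time, and put
$Z_r=g_r^{-1}Fhg_r$ on all of $\T\times\R$. This field is annihilated by $X$ and
$V$, so it solves \eqref{lin} along $J_r$. So does $J_r^{-1}\partial_rJ_r$. At
$t=0$ the two fields agree, and by \eqref{da} and \eqref{def} they induce the
same variation of $a$. As $\kappa\ne0$, their time derivatives agree there too.
Uniqueness for \eqref{lin} gives
\[
 \partial_rJ_r=J_rZ_r\qquad\text{on }\T\times\R .
\]

On the plane $p=p_0$ we have $Z_r=0$, and so
$\partial_rj_r=F'g_r^{-1}hg_r\,dp$. The potential of $V$ is
$\mu(j_+-\kappa j_x)$, and $dp$ vanishes on $\partial_+-\kappa\partial_x$. Hence
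$V$ does not depend on $r$ on this plane. Neither does the initial frame, and
therefore neither does $g_r$. The $r$-derivative of $g_r\Phi_rg_r^{-1}$ is then
$\frac12\sin\theta\,F'h$, while that of the amplitude is $-\sin\theta\,F'h$. So
$\Psi$ does not depend on $r$ on the plane.
\end{proof}

\subsection*{Existence of deformations}
Given a family $(J,g)(\tau)$, put
\[
 \xi=(\partial_\tau g)g^{-1},\quad \beta=gj_xg^{-1},\quad
 B=\mu\beta-(\partial_xg)g^{-1},\quad
 \Gamma=\partial_xh+[B+(1-\mu)\beta,h].
\]
The first equation in \eqref{def} gives $g(\partial_\tau j_x)g^{-1}=\Gamma$, and
hence
\begin{equation}\label{evol}
 \partial_\tau\beta=[\xi,\beta]+\Gamma,\qquad
 \partial_\tau B=-\partial_x\xi+[\xi,B]+\mu\Gamma .
\end{equation}
Conjugated by $g$, the second reads
$\partial_u\xi+[\rho_\tau,\xi]+\partial_\tau\rho_\tau=\partial_xh+[B,h]$, which
is
\begin{equation}\label{constr}
 \partial_u\xi+[\rho_\tau,\xi]=[B,h].
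\end{equation}

Conversely, any solution $(\xi,B,\beta)$ of \eqref{evol} and \eqref{constr} on a
band, with the right initial values, comes from a deformation. Indeed, integrate
$\partial_\tau g=\xi g$ and $\partial_\tau J=Jg^{-1}hg$. The fields $B,\beta$
computed from this family also solve \eqref{evol}. For given $\xi$ that system
is an ordinary differential equation at each point, so they are the fields we
started with.

We will solve \eqref{constr} in the form $\xi=\mathcal KB+m$. Here $m$ is a
lower-order term. The operator $\mathcal K$ is symmetric, and acts on each
Fourier mode in $u$ by a matrix function of $(p,\tau)$ whose derivatives are
bounded uniformly in the mode. Then $\partial_x\mathcal K$ is of first order, is
skew up to a bounded operator on $L^2(\T)$, and has first-order commutators with
derivatives. The other terms in \eqref{evol} are polynomial and tame on
$H^k(\T)$ for $k\ge2$. The energy method for semilinear symmetric hyperbolic
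systems therefore gives a smooth solution for $|\tau|\le\tau_0$. The time
$\tau_0$ and all the Sobolev bounds are uniform when $\mathcal K$, $h$ and the
initial values range over bounded sets.

\begin{lemma}\label{branch}
Suppose that $\dd$ has a small frame with $\rho=0$ near $p_0$, and drifts at
$p_0$. Then $\dd$ is a limit of turbulent data.
\end{lemma}

\begin{proof}
Since $\g$ has no centre, some element $\sigma$ of a basis of $\g$ is such that
$[\sigma,D(p_0,T)]$ is not $o(T)$. We construct a deformation with the constant
profile $h=\sigma$ near $p_0$.

Replace $g$ by $k(p)g$, where $k(p_0)=1$ and $\partial_xk=k\bar B$ near $p_0$.
This makes $\bar B=0$ near $p_0$ and preserves the hypotheses. Let $\chi(p)$ be
a cutoff supported in a short interval, with $\chi=1$ near $p_0$. For $B$ of
mean zero, put $\mathcal KB=\partial_u^{-1}[B,\sigma]$, again of mean zero, and
\[
 \xi=\mathcal KB+m,\qquad
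 m=-\frac{\chi}{\sin\theta}\int_{p_0}^p\overline{[\mathcal KB,B]+\mu\Gamma}\,dp .
\]
Solve \eqref{evol} on the whole torus, after subtracting the mean from the
initial value of $B$ and from the right-hand side of its equation. Near $p_0$
both of these means vanish, the second by the choice of $m$. So \eqref{evol} and
\eqref{constr} hold on a band around $p_0$, and we have a deformation there.

Take $F$ supported in this band, with $F(p_0)=0$ and $F'(p_0)=1$. As
$\delta\to0$ we have $\dd^{\delta F}\to\dd$. For small $\delta\ne0$, the frame
of $\dd^{\delta F}$ is small and its amplitude at $p_0$ is
$-\delta\sin\theta\,\sigma$. Its drift at $p_0$ is that of $\dd$, by Lemma
\ref{cut}. So $\dd^{\delta F}$ is turbulent by Proposition \ref{shock}.
\end{proof}

From now on $\sigma\in\g$ is a fixed diagonal matrix whose entries are $i$ times
distinct integers.

\begin{lemma}\label{open}
Let $\dd_k=(J_k,g_k,\epsilon_k\nu_k)$ be data in a fixed closed direction, with
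$\nu_k(p)$ diagonal, $0<\epsilon_k\to0$, and
$(J_k,g_k,\nu_k)\to(J,g,\sigma)$ in $C^\infty$. If each $\dd_k$ drifts at some
$p_k$, then $(J,g,0)$ is a limit of turbulent data.
\end{lemma}

\begin{proof}
We deform $\dd_k$ so that its amplitude vanishes near $p_k$. With a fixed cutoff
$\chi$ equal to one near $0$, put
\[
 H_k(p)=\sigma+\chi(p-p_k)\Bigl(\frac1{p-p_k}\int_{p_k}^p\nu_k-\sigma\Bigr).
\]
Then $H_k\to\sigma$ in $C^\infty$. Take the profile $h=\epsilon_kH_k$ on the
whole circle. Solve \eqref{constr} by
\[
 \xi=\mathcal KB=-(\partial_u+\ad\rho_\tau)^{-1}(\ad h)B
\]
on the off-diagonal entries, with $\mathcal K=0$ on the diagonal. Let $iH_{lm}$
and $i\nu_{lm}$ be the eigenvalues of $\ad H_k$ and $\ad\nu_k$ on the $(l,m)$
entry. On the $n$th Fourier mode of that entry, $\mathcal K$ is multiplication
by the real function
\[
 -\frac{\epsilon_kH_{lm}}
 {2\pi n/\ell+\epsilon_k(\nu_{lm}-\tau\sin\theta\,H_{lm}')}.
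\]
For $|\tau|\le1$ and large $k$, this is bounded with all its derivatives,
uniformly in $n$ and $k$. Indeed, for $n\ne0$ the denominator has modulus at
least $\pi/\ell$. For $n=0$ the factor $\epsilon_k$ cancels, and $\sigma$ has
distinct entries.

The deformations therefore exist for $|\tau|\le\tau_0$, with $\tau_0$ and all
bounds independent of $k$. In particular $Z=O(\epsilon_k)$ in $C^\infty$,
including its $\tau$-derivatives. By \eqref{def}, $J$ and $a$ change by
$O(\epsilon_k)$ in $C^\infty$.

Fix $F_0$ with $|F_0|\le\tau_0$ and $F_0(p)=p/\sin\theta$ near $0$, and put
$F(p)=F_0(p-p_k)$. Then $\dd_k^F\to(J,g,0)$, and the frame of $\dd_k^F$ is small
for large $k$. Near $p_k$ its amplitude is
\[
 \epsilon_k\bigl(\nu_k-((p-p_k)H_k)'\bigr)=0 .
\]
It drifts at $p_k$ by Lemma \ref{cut}, so Lemma \ref{branch} applies to it.
\end{proof}

\section{Null monodromy and density}\label{sdense}

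\begin{lemma}\label{null}
The data with null monodromy in some closed direction are dense in $\mathcal P$.
\end{lemma}

\begin{proof}
Take any datum and any closed direction $\theta_0$. We make three arbitrarily
small changes, keeping $J$ fixed.

The monodromy, based on a circle crossing each line once, is a loop in $G$.
Every nearby loop can be obtained by a small change of $a$ in a collar of that
circle. Matrices with a repeated eigenvalue form a finite union of submanifolds
of codimension at least three, so we may assume that the loop avoids them. Their
complement is the product of the flag manifold and an open alcove, and loops in
the flag manifold lift to $G$. Hence there is a frame $g$ with diagonal
amplitude $\rho(p)$.

Choose a closed direction $\theta_1\ne\theta_0$ near $\theta_0$. Pass to the
datum with $X_{\theta_1}=g^{-1}(\partial_{\e_1}+\rho)g$, where $\rho$ is the
same function on $\T$. Since $\e_1$ is transverse to the level sets of $p$, we
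can write $\rho=c+\partial_{\e_1}k$, with $c$ constant and $k(p)$ periodic, both
diagonal. So $X_{\theta_1}=g_1^{-1}(\partial_{\e_1}+c)g_1$ with $g_1=\exp(k)g$.

Finally, choose a closed direction $\theta$ near $\theta_1$ with $\ell$ large,
and a diagonal $c'\in\g$ within $O(1/\ell)$ of $c$ such that $\exp(\ell c')=1$.
The datum with $X_\theta=g_1^{-1}(\partial_\e+c')g_1$ has null monodromy.
\end{proof}

\subsection*{Two directions}
Let $\dd=(J,g,0)$ have null monodromy in the closed direction $\theta$, and fix
a small $\epsilon>0$. For a closed direction $\theta'\ne\theta$ near $\theta$,
let $\epsilon'$ be a multiple of $2\pi/\ell'$ nearest to $\epsilon$. Let $\dd'$
be the datum with the same $J$ and with
\[
 X_{\theta'}=g^{-1}(\partial_{\e'}+\epsilon'\sigma)g .
\]
As $\theta'\to\theta$ we have $\ell'\to\infty$, so
$\dd'\to(J,g,\epsilon\sigma)$. The datum $\dd'$ has three useful frames.
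\begin{itemize}
\item In the direction $\theta'$ it has a frame $g'$, equal to $g$ at $t=0$,
with constant amplitude $\epsilon'\sigma$.
\item Since $\exp(\ell'\epsilon'\sigma)=1$, multiplying $g'$ on the left by a
diagonal function gives a frame $g''$ with amplitude zero.
\item In the direction $\theta$, the monodromy of $(J,g,\epsilon\sigma)$ has
distinct eigenvalues. So $\dd'$ has a small frame $g_1$ with diagonal amplitude
$\epsilon\nu(p)$, where $(g_1,\nu)\to(g,\sigma)$ in $C^\infty$ at $t=0$ as
$\theta'\to\theta$.
\end{itemize}

\begin{proposition}\label{two}
If $\theta'$ is close enough to $\theta$, then $\dd'$ drifts somewhere, either
for the frame $g_1$ in the direction $\theta$ or for the frame $g''$ in the
direction $\theta'$.
\end{proposition}

\begin{proof}
On $\T\times\R$ put
\[
 n=g_1^{-1}\sigma g_1,\qquad n'=g'^{-1}\sigma g'=g''^{-1}\sigma g'' .
\]
We claim that
\begin{equation}\label{close}
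 \sup_t\|n-n'\|_{L^2(\T)}\longrightarrow0\qquad\text{as }\theta'\to\theta .
\end{equation}

Apply Lemma \ref{cons} to $g'$, with $c=\epsilon'\sigma$ and $\mathcal M=1$.
Apply it also to $g_1$ with $c=\epsilon\sigma$. In that case $\mathcal M$ is $1$
on the diagonal and $X_cX^{-1}$ off it, and is close to $1$ because $\nu$ is
close to $\sigma$. In both cases $w$ is bounded in $L^2(\T)$, uniformly in $t$
and $\theta'$. So are $A$ and $\Phi$, by the conservation of energy. We have
$\nabla_un=[\Phi,n]$ and $\nabla_pn=g_1^{-1}[w,\sigma]g_1$, and likewise for
$n'$ in its own coordinates. Hence $n$ and $n'$ are uniformly bounded in
$H^1(\T)$.

It follows that $X_\theta n'=(X_\theta-X_{\theta'})n'=\nabla_{\e-\e'}n'$ tends
to zero in $L^2$, uniformly in $t$. In the frame $g_1$, the operator $X_\theta$
has a bounded inverse on off-diagonal matrices; recall that $\epsilon$ is fixed.
Therefore $[n,n']\to0$ in $L^2$, uniformly in $t$.

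The norm $\|n-n'\|_{L^2}$ is continuous in $t$, and tends to zero at $t=0$. If
\eqref{close} failed, then for every small $\delta>0$ there would be a sequence
of directions $\theta'\to\theta$ and of times at which it equals $\delta$. By
Rellich's theorem we could pass to limits $n_\infty,n'_\infty\in H^1(\T)$. These
commute and are conjugate to $\sigma$ almost everywhere. The $H^1$ function
$|n_\infty-n'_\infty|^2$ thus takes its values in a finite set depending only on
$\sigma$, and so is constant. Its integral cannot equal $\delta^2$ for small
$\delta>0$. This proves \eqref{close}.

Now suppose that $\dd'$ drifts nowhere for either frame, and let $M_T$ denote
the mean over $\T\times[0,T]$. For the frame $g_1$,
\[
 \langle\Psi,\sigma\rangle
 =\langle\Phi,n\rangle+\tfrac12\epsilon\langle\nu,\sigma\rangle .
\]
The mean $M_T$ of the left-hand side is the mean over $p$ of
$\langle D(p,T)/T,\sigma\rangle$. It tends to zero by Lemma \ref{bounds} and
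dominated convergence. The same argument for $g''$ gives
$M_T\langle\Phi,n'\rangle\to0$. Subtracting, we obtain
\[
 \tfrac12\epsilon\,M_T\langle\nu,\sigma\rangle
 \le|M_T\langle\Phi,n-n'\rangle|+o(1)\le C\sup_t\|n-n'\|_{L^2}+o(1)
\]
as $T\to\infty$, with $C$ independent of $\theta'$. The left-hand side does not
depend on $T$, and tends to $\frac12\epsilon|\sigma|^2>0$ as
$\theta'\to\theta$. This contradicts \eqref{close}.
\end{proof}

\subsection*{Proof of the Main Theorem}
Global existence is Lemma \ref{global}. For {\bf1)}, Lemma \ref{null} reduces us
to showing that each $\dd=(J,g,0)$ is a limit of turbulent data. Take
$\epsilon_k\to0$. Choose $\theta'_k$ so close to $\theta$ that Proposition
\ref{two} applies, that the data $\dd'_k$ tend to $\dd$, and that the pairs
$(g_1,\nu)$ tend to $(g,\sigma)$. If infinitely many $\dd'_k$ drift in the
direction $\theta'_k$, then each of those is a limit of turbulent data by Lemma
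\ref{branch}, and so is $\dd$. Otherwise infinitely many drift in the direction
$\theta$, and Lemma \ref{open} gives the same conclusion.

For {\bf2)}, take rational numbers $s>3/2$ and $\gamma<s-3/2$, a positive
integer $L$ and a sign. The set of data for which
\[
 \|J(t)\|_s>L|t|^\gamma\quad\text{for some $t$ with $\pm t>L$}
\]
is open, by Lemma \ref{global}. It is dense by {\bf1)} and the symmetry
$(x,y,t)\mapsto(-x,-y,-t)$ of \eqref{ward}. Since the norms increase with $s$,
the set in {\bf2)} is the intersection of these countably many sets. It is a
dense $G_\delta$ by Baire's theorem. The H\"older norms are treated in the same
way. This completes the proof. \qed

\begin{remark}
The proof of Proposition \ref{shock} locates the growth. Along a sequence of
times $T\to\infty$, the gradient of $J$ varies by a definite amount across a
layer of width $1/T$ next to one fixed null plane. The exponent $s-3/2$ is the
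cost of such a layer in $H^s$.
\end{remark}

\begin{remark}
We have not proved an upper bound for generic growth, nor that the norms tend to
infinity along all times. We also leave open the range $1<s\le3/2$, and in
particular whether generic orbits are precompact in the energy space.
\end{remark}

\end{document}
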